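# Tempered conformal blocks of $W$-algebras and Verlinde loop operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a space of analytic $W_N$ conformal blocks on the punctured sphere, for every rank and central charge and with no semi-degeneracy assumption. These tempered blocks are defined by a growth condition on the correlators of currents, and are freely parameterized by sequences. We prove that the insertion of any number of degenerate fields into a tempered block converges, continues along every path, and has an operator-valued monodromy. Weighted traces of this monodromy, the Verlinde loop operators, represent the HOMFLYPT skein algebra. At $c=N-1$ the isomonodromic blocks of Fuchsian systems are their joint eigenvectors, and for irreducible non-resonant systems this property determines the block.

## 1 Introduction

The correspondence between conformal blocks and isomonodromic deformations [GIL12, ILT] rests on the monodromy of a degenerate field. Carried around a loop, this field acts on conformal blocks by a matrix of operators. At a special central charge the operators commute, and their diagonalization solves a Riemann–Hilbert problem. Gavrylenko, Iorgov and Lisovyy [GIL18] carried this out for the $W_N$-algebra with $c=N-1$, when all punctures but two are semi-degenerate.

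The restriction comes from a basic difficulty. For $N\ge3$, the Ward identities leave infinitely many matrix elements of a general vertex operator undetermined [BW, GIL18]. If these are chosen at will, even the composition with one degenerate field may diverge. The introduction of [GIL18] asks for a definition of the general vertex operator at generic $c$ which makes this composition converge, gives it consistent global monodromy, and is compatible with the Verlinde loop operators of [AGGTV, DGOT].

Partial answers are known. For $c=N-1$, general vertex operators were built from Fuchsian systems in [G, GM]. For generic $c$, the skein relations between loop operators were derived in [CGT] assuming that the monodromy exists. Coman, Pomoni and Teschner [CPT] computed the monodromy for $N=3$ and blocks given by screening integrals, whose weights satisfy integrality conditions. They also identified the obstacle to a general treatment: the differential equations for the degenerate field do not close.

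Our purpose is to solve this problem for all $N$ and $c$. We call a block *tempered* if its correlators of currents satisfy

$$\bigl|\langle U_{s_1}(z_1)\cdots U_{s_k}(z_k)\rangle\bigr|^{1/D}=o(D),\qquad D=s_1+\dots+s_k, \tag{1.1}$$

when the points stay in a compact set, at mutual distances at least of order $D^{-1/2}$. On a sphere with $n\ge3$ punctures, of which one carries a generic weight and the others arbitrary weights, we prove the following.

1. Tempered blocks are freely parameterized by the sequences obeying (1.1) (Theorem 3.2). For three-point $W_3$ blocks these are the sequences with $|f(k)|^{1/k}=o(k^3)$, and the exponent $3$ is optimal (Remark 4.4).
2. Their compositions with any number of degenerate fields converge and continue analytically along all paths. The monodromy preserves the class of tempered blocks (Theorems 4.1 and 4.2).
3. The Verlinde loop operators represent the HOMFLYPT skein algebra of the punctured sphere (Theorem 5.2). Links with linearly independent classical trace functions give linearly independent operators at generic $c$ (Corollary 5.4).
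4. At $c=N-1$, the block of an irreducible non-resonant Fuchsian system spans a joint eigenspace of these operators (Theorem 5.3). This is a converse to the construction of tau functions from conformal blocks.

Instead of closing the differential equations, we solve the whole infinite hierarchy. The main step is Proposition 3.1, which shows that reduction by Ward identities costs only a factor $D^{3/4}$ per unit of spin. Since $3/4<1$, the hierarchy can be integrated globally in a scale of Banach spaces, following Ovsyannikov [O].

Several other works are related to ours. The quadratic operator products of Miura generators are due to Lukyanov [L], and their bilocal form to Procházka [P]. Our derivation uses the link with Calogero operators explained by Gaiotto and Rapčák [GR]. The weighted trace is a Markov trace of the type studied by Wenzl [W]. For the Virasoro algebra, the relation of loop operators to skein algebras is discussed in [GT, HN], and the modular functor for $c>25$ is constructed in [BGKRX]. Recent work on $W_N$ blocks includes the convergence of torus blocks with a semi-degenerate field [LF] and a spectral network construction at $c=2$ [H].

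Section 2 fixes the definitions, and Section 3 contains the main estimate. The monodromy is constructed in Section 4. Section 5 treats loop operators and isomonodromy. Three algebraic arguments are given in the appendices.

## 2 $W_N$-algebras and their conformal blocks

### 2.1 Currents and degenerate fields

Fix $N\ge2$ and $\beta\in\mathbb C^\times$, and put

$$\alpha=\beta^{-1}-\beta,\qquad q=e^{i\pi\beta^2},\qquad c=(N-1)\bigl(1-N(N+1)\alpha^2\bigr).$$

Every complex $c$ occurs. Let $J_i=\partial\phi_i$, $i=1,\dots,N$, be currents with $J_i(z)J_j(w)\sim\delta_{ij}(z-w)^{-2}$. The Miura transformation [FL]

$$L(z)=(\alpha\partial+J_1)\cdots(\alpha\partial+J_N)=\sum_{s=0}^N U_s(z)(\alpha\partial)^{N-s} \tag{2.1}$$

defines $U_0=1$ and currents $U_s(z)=\sum_p U_{s,p}z^{-p-s}$ of spin $s$. At $\alpha=0$, the symbol $\alpha\partial$ is read as a central variable. These currents generate the product of $W_N$ with a Heisenberg algebra. The Heisenberg factor has a unique block on the sphere when charge is conserved, so it does not change the space of blocks.

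**Lemma 2.1.** *There are constants $C_{st}^{uv}$, polynomial in $\alpha$, such that*

$$U_s(z)U_t(w)=\sum_{u+v\le s+t-2}C_{st}^{uv}\,\frac{U_u(z)U_v(w)}{(z-w)^{s+t-u-v}}+\text{regular}. \tag{2.2}$$

The proof is in Appendix A. What matters is that the total spin drops by at least two and that no derivatives appear.

For $\boldsymbol\theta\in\mathbb C^N$, define $u_s(\boldsymbol\theta)$ by

$$\sum_{s=0}^N u_s(\boldsymbol\theta)\prod_{k=0}^{N-s-1}(x-k\alpha)=\prod_{i=1}^N(x+\theta_i). \tag{2.3}$$

The Verma module $\mathsf M_{\boldsymbol\theta}$ is generated by a vector $|\boldsymbol\theta\rangle$ annihilated by the positive modes, on which $U_{s,0}=u_s(\boldsymbol\theta)$. We use two standard facts [A, BS]:

- The ordered monomials in the negative modes give a PBW basis of $\mathsf M_{\boldsymbol\theta}$.
- The module is irreducible if $\beta(\theta_i-\theta_j)\notin\mathbb Z+\beta^2\mathbb Z$ for all $i\ne j$.

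In the irreducible case $\mathsf M_{\boldsymbol\theta}$ is isomorphic to the Fock module with momenta $\theta_i+(N-i)\alpha$, for any ordering of the components of $\boldsymbol\theta$.

We call $\boldsymbol\theta$ *generic* if $\beta(\theta_i+\theta_j-\theta_k-\theta_l)\notin\mathbb Z+\beta^2\mathbb Z$ whenever the unordered pairs $\{i,j\}$ and $\{k,l\}$ differ. This implies irreducibility and is preserved by shifts in $\beta\mathbb Z^N$.

Let $U'_k$ be the Miura currents built from $J_2,\dots,J_N$. Put $\psi={:}e^{\beta\phi_1}{:}$ and $\psi_k=U'_k\psi$, so that $\psi_0=\psi$ and $\psi_N=0$. From $U_s=U'_s+J_1U'_{s-1}+\alpha\partial U'_{s-1}$ and $\alpha+\beta=\beta^{-1}$ we obtain

$$U_s(z)\psi(y)=\frac{\beta\,\psi_{s-1}(y)}{z-y}+\psi_s(y)+\beta^{-1}\partial\psi_{s-1}(y)+O(z-y). \tag{2.4}$$

Let $\mathbf h_i$ be the standard basis of $\mathbb C^N$. For generic $\boldsymbol\theta$, use the Fock realization in which $\theta_i$ comes first. Then $\psi$ becomes the degenerate vertex operator $\Psi_i(y)$ from $\mathsf M_{\boldsymbol\theta}$ to $\mathsf M_{\boldsymbol\theta+\beta\mathbf h_i}$, with

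$$\Psi_i(y)|\boldsymbol\theta\rangle=y^{\lambda_i(\boldsymbol\theta)}\bigl(|\boldsymbol\theta+\beta\mathbf h_i\rangle+O(y)\bigr),\qquad \lambda_i(\boldsymbol\theta)=\beta\bigl(\theta_i+(N-1)\alpha\bigr).$$

### 2.2 Conformal blocks

Fix $n\ge3$ punctures $x_0=0,x_1,\dots,x_{n-1}=\infty$ with complement $\Sigma$, and weights $\boldsymbol\theta_0=\boldsymbol\theta,\boldsymbol\theta_1,\dots,\boldsymbol\theta_{n-1}$. Let $\mathbf y=(y_1,\dots,y_m)$ be $m\ge0$ distinct points of $\Sigma$. We always impose charge conservation, $u_1(\boldsymbol\theta_{n-1})=\sum_{a<n-1}u_1(\boldsymbol\theta_a)+m\beta$. The letter $X$ denotes a product of currents, and $|X|$ its total spin.

**Definition 2.2.** A *system of correlators* at $\mathbf y$ is a family of rational functions $\langle U_{s_1}(z_1)\cdots U_{s_k}(z_k)\rangle$, $k\ge0$, symmetric in the pairs $(s_j,z_j)$. The only singularities of $\langle U_s(z)X\rangle$ in $z$ are the following.

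- **(a)** At the position of another current, it obeys (2.2).
- **(b)** At a finite puncture it equals $u_s(\boldsymbol\theta_a)(z-x_a)^{-s}\langle X\rangle+O((z-x_a)^{1-s})$. At infinity it equals $u_s(\boldsymbol\theta_{n-1})z^{-s}\langle X\rangle+O(z^{-s-1})$.
- **(c)** At $y_j$ it has at most a simple pole. The residue is denoted by $\beta\langle\psi_{s-1}(y_j)X\rangle$, and $\langle\psi_0(y_j)X\rangle=\langle X\rangle$.

A *block with $m$ degenerate fields* is a germ of a holomorphic family of such systems, depending on $\mathbf y$, which also satisfies:

- **(d)** The constant term at $z=y_j$ is $\langle\psi_s(y_j)X\rangle+\beta^{-1}\partial_{y_j}\langle\psi_{s-1}(y_j)X\rangle$, with $\psi_N=0$.

For $m=0$ these are the usual conformal blocks of Verma modules (Appendix B). For $m=0$ and $n=3$ they are the general vertex operators.

Taking residues at $z=0$, one can evaluate a block $F$ on any word in the modes applied to $|\boldsymbol\theta\rangle$, in the presence of other currents. By induction on the spin, (a) and (b) reduce every word to PBW monomials exactly as in $\mathsf M_{\boldsymbol\theta}$. Hence $F(v)$ is well defined for $v\in\mathsf M_{\boldsymbol\theta}$.

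**Definition 2.3.** A system of correlators is *tempered* if, for every compact $\mathcal K\subset\Sigma\setminus\{y_1,\dots,y_m\}$ and all $\delta,\varepsilon>0$, there is $C$ such that

$$|\langle X\rangle|\le C(\varepsilon D)^D,\qquad D=|X|,$$

whenever the currents of $X$ lie in $\mathcal K$ at mutual distances at least $\delta D^{-1/2}$. A block is tempered if this holds uniformly for $\mathbf y$ near the base point.

We write $\mathcal B_m(\boldsymbol\theta)$ for the space of tempered blocks, the weights at the other punctures being fixed.

## 3 Tempered blocks

### 3.1 The main estimate

Let $\mathbf y$ range over a closed polydisc $\mathcal Y$. The points $y_j$ may collide with each other or with punctures inside $\mathcal Y$. Put

$$d_s=\max\{0,\ (n-2)(s-1)+m-1\}.$$

Choose disjoint closed discs $\Omega_i\subset\Sigma$ avoiding the range of the $y_j$. Label each by a spin $s_i$, so that $d_s$ discs have spin $s$. The discs are assumed small, in a sense specified after (3.2). In $\Omega_i$ choose points $w_{i,1},w_{i,2},\dots$ with $|w_{i,k}-w_{i,l}|\ge\delta_0/\sqrt{\max(k,l)}$ for $k\ne l$, for example by listing successive dyadic grids.

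For a multi-index $\nu=(\nu_i)$ of non-negative integers, set

$$X_\nu=\prod_i\prod_{k\le\nu_i}U_{s_i}(w_{i,k}),\qquad |\nu|=\sum_is_i\nu_i,\qquad f(\nu)=\langle X_\nu\rangle .$$

We call $f$ the *data* of the system. A vector $f$ is *tempered* if $|f(\nu)|\le C_\varepsilon(\varepsilon|\nu|)^{|\nu|}$ for every $\varepsilon>0$.

**Proposition 3.1.** *Let $\mathcal K\subset\Sigma$ be compact and disjoint from the discs and from the range of the $y_j$, and let $\delta>0$. There are constants $K,\Lambda$ with the following property. Suppose that $X_*=U_{t_1}(z_1)\cdots U_{t_l}(z_l)X_{\nu}$ has spin $D\ge 1$, and that the $z_j\in\mathcal K$ are at mutual distances at least $\delta D^{-1/2}$. Then every system of correlators satisfies*

$$\langle X_*\rangle=\sum_{|\nu'|\le D}a(\nu')f(\nu'),\qquad\sum_{\nu'}|a(\nu')|\,\mu^{|\nu'|}\le\Lambda^{2l}\mu^D\quad\text{for all }\mu\ge KD^{3/4}. \tag{3.1}$$

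*The coefficients $a(\nu')$ do not depend on the system and are holomorphic in $\mathbf y\in\mathcal Y$.*

*Proof.* The idea is to write the Ward identities as a fixed point problem and to choose weights that make it a contraction.

*Sites.* Call *sites* the points $z_j$ and the points $w_{i,k}$ with $k\le D$. They are at mutual distances at least $2r$, where $r=\delta'D^{-1/2}$ and $\delta'$ is a small constant. Fix a compact neighbourhood $\mathcal K'$ of $\mathcal K\cup\bigcup\Omega_i$ which avoids the punctures and the $y_j$ and contains the $r$-neighbourhood of every site.

A *configuration* is a product $X$ of currents at distinct sites with $|X|\le D$. We also consider *extended configurations* $U_s(z)X$ of spin at most $D$. Here $z\in\mathcal K'$ is any point at distance at least $r$ from the occupied sites.

*Ward identity.* Given $U_s(z)X$, let $w_i$ be the first vacant site in $\Omega_i$, for each $i$ with $s_i=s$. Put

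$$\Pi(\zeta)=\frac{\prod_{a<n-1}(\zeta-x_a)^{s-1}\prod_j(\zeta-y_j)}{\prod_{s_i=s}(\zeta-w_i)},\qquad k(\zeta)=\frac{\Pi(\zeta)}{\Pi(z)(\zeta-z)} .$$

Since $\Pi=O(\zeta^s)$ at infinity, conditions (b) and (c) and the residue theorem give

$$\langle U_s(z)X\rangle=\sum_{s_i=s}\ell_i\langle U_s(w_i)X\rangle+\ell_0\langle X\rangle-\sum_{w\text{ occupied}}\operatorname*{Res}_{\zeta=w}\,k(\zeta)\langle U_s(\zeta)X\rangle . \tag{3.2}$$

The coefficients are holomorphic in $\mathbf y$, and $|\ell_0|+\sum|\ell_i|\le C_1$ for a constant $C_1\ge1$. For $i'\ne i$, the coefficient $\ell_{i'}$ contains the factor $z-w_i$. We take the discs so small that $\sum_{i'\ne i,0}|\ell_{i'}|\le\frac14$ when $z\in\Omega_i$ and $s_i=s$.

*The residues.* Let $U_t$ occupy the site $w$, and let $X^{w,v}$ be $X$ with this current replaced by $U_v$. By (a), the polar part of $\langle U_s(\zeta)X\rangle$ at $w$ is that of

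$$\sum_{u,v}C_{st}^{uv}(\zeta-w)^{-p}\langle U_u(\zeta)X^{w,v}\rangle,\qquad p=s+t-u-v\ge2 .$$

The pole has order at most $2N$. We extract its coefficients by integrating over $|\zeta-w|=r$, where only extended configurations occur (or configurations, if $u=0$).

Partial fractions show that $|k(\zeta)|\le C\kappa_w$ for $|\zeta-w|\le r/2$, where $\kappa_w=|z-w|^{-1}+\sum_i|w_i-w|^{-1}$. By the Cauchy inequalities, the residue at $w$ is therefore at most

$$C\,r\kappa_w\sum_{u,v}r^{-p}\sup_{|\zeta-w|=r}|\langle U_u(\zeta)X^{w,v}\rangle| . \tag{3.3}$$

The $j$-th closest occupied site to $z$, or to $w_i$, is at distance at least a constant times $r\sqrt j$. At most $D$ sites are occupied, so $\sum_wr\kappa_w\le C\sqrt D$.

*Weights.* Call a current *misplaced* unless it lies in a disc whose label is its spin. A *hole* is a vacant site $w_{i,k}$ such that some $w_{i,k'}$ with $k'>k$ is occupied. Define

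$$\operatorname{def}X=2\,\#\{\text{misplaced currents}\}+\#\{\text{holes}\}.$$

The configurations of defect zero are exactly the $X_\nu$. We have $\operatorname{def}(U_s(w_i)X)\le\operatorname{def}X$ and $\operatorname{def}X^{w,v}\le\operatorname{def}X+2$.

Put $\Lambda=8C_1$. Give a configuration the weight $\mu^{|X|}\Lambda^{\operatorname{def}X}$, and an extended configuration the weight $2C_1\mu^{|X|+s}\Lambda^{\operatorname{def}X}$. Suppose that all correlators on the right of (3.2) are bounded by their weights. For $K$ large we have $r\mu\ge1$ and $\mu\ge8C_1$. By (3.3), the last sum in (3.2) is then at most

$$C\sqrt D\,(r\mu)^{-2}\,\mu^{|X|+s}\Lambda^{\operatorname{def}X}\le\tfrac14\,\mu^{|X|+s}\Lambda^{\operatorname{def}X}.$$

This is where $\mu\ge KD^{3/4}$ is used.

*Contraction.* We assign one equation (3.2) to each extended configuration and to each configuration of positive defect. In each case we compare the right side with the weight of the left side.

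1. For an extended configuration the ratio is at most $(C_1+\frac14)/2C_1\le\frac34$.
2. If a configuration has a misplaced current, write it as $U_s(z)X$ with that current in front. Removing the current lowers the defect, so the ratio is at most $(C_1+\frac14)/\Lambda\le\frac34$.
3. Otherwise some $\Omega_i$ has a hole. Let $U_s(z)$ be the last current in that disc. Removing it does not raise the defect, and moving it to $w_i$ lowers the defect. The ratio is at most $C_1/\Lambda+\frac14+C_1/\mu+\frac14\le\frac34$.

The equations thus form a linear contraction in the weighted supremum norm, with the data as source. They do not involve $\mu$. For any source, the Neumann series gives a unique solution, holomorphic in $\mathbf y$ and of norm at most $\max_{|\nu'|\le D}|f(\nu')|\mu^{-|\nu'|}$. Since $\operatorname{def}X_*=2l$, this proves (3.1). ∎

It is convenient to measure growth by

$$\varpi_d=\prod_{j=1}^d(\varepsilon j+L).$$

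A vector is tempered exactly when it is $O(\varpi_{|\nu|})$ for every $\varepsilon$, whatever the choice of $L\ge1$.

Take $\mu=(\varepsilon D+L)/e$. If $L\ge L(\varepsilon)$, then $\mu\ge KD^{3/4}$ for all $D$. The geometric mean of the last $D-d$ factors of $\varpi_D$ is at least $\mu$, because $D!\ge(D/e)^D$. Hence $\varpi_d\,\mu^{D-d}\le\varpi_D$, and (3.1) gives

$$|f(\nu')|\le\varpi_{|\nu'|}\ \text{ for all }\nu'\quad\Longrightarrow\quad\sum_{\nu'}|a(\nu')f(\nu')|\le\Lambda^{2l}\varpi_D . \tag{3.4}$$

The constant $\Lambda$ is independent of $\varepsilon$ and $L$.

### 3.2 Parameterization of blocks

**Theorem 3.2.** *A system of correlators is determined by its data, and it is tempered if and only if its data are tempered. For $m=0$ and arbitrary weights, every vector $f$ is the data of a block. Thus $\mathcal B_0(\boldsymbol\theta)$ is isomorphic to the space of all tempered vectors.*

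*Proof.* By (3.1), the data determine each correlator on an open set, hence everywhere. A tempered system clearly has tempered data.

Conversely, suppose the data are tempered. By (3.4), the bound of Definition 2.3 holds on compact sets disjoint from the discs. In particular, the data for any second family of discs, disjoint from the first, are tempered. The second family can be chosen to avoid any given $\mathcal K$, so the bound holds on $\mathcal K$.

The existence of a block with prescribed data is proved in Appendix B. ∎

For $N=n=3$ there is a single disc. A general $W_3$ vertex operator is then an arbitrary sequence $f(k)=\langle U_3(w_1)\cdots U_3(w_k)\rangle$, and it is tempered when $|f(k)|^{1/k}=o(k^3)$.

## 4 Monodromy of degenerate fields

### 4.1 Analytic continuation

We work with vectors $g=(g_k(\nu))$, $0\le k<N$, and give $g_k(\nu)$ the degree $k+|\nu|$. Say that a row-finite matrix $A$ has *order $p$ and norm at most $C$* if $|g|\le\varpi_{\deg}$ implies $|Ag|\le C\varpi_{\deg+p}$, for all $\varepsilon$ and all $L\ge L(\varepsilon)$.

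The sequence $d\mapsto\varpi_{d+j}/\varpi_j$ is of the same type as $\varpi$, with $L+\varepsilon j$ in place of $L$. Therefore orders add and norms multiply under composition.

**Theorem 4.1.** *A tempered block with $m$ degenerate fields continues analytically along every path in the space of configurations of $m$ distinct points of $\Sigma$. The continuation is again a tempered block.*

*Proof.* It suffices to extend the germ to any product $\Delta_1\times\dots\times\Delta_m$ of disjoint closed discs in $\Sigma$ whose interior contains the base point. We extend in one variable at a time, treating the others as parameters, and describe the step for $y_1$.

Let $\mathcal C$ be a circle slightly larger than $\partial\Delta_1$, and choose the $\Omega_i$ outside $\mathcal C$ and the $\Delta_j$. The quantities $g_k(\nu)=\langle\psi_k(y_1)X_\nu\rangle$ are tempered near the base point, by (c) and (3.4). Condition (d) says that

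$$\partial_{y_1}g_{s-1}(\nu)=-\beta g_s(\nu)+\frac{\beta}{2\pi i}\oint_{\mathcal C}\frac{\langle U_s(\zeta)X_\nu\rangle}{\zeta-y_1}\,d\zeta .$$

By Proposition 3.1, the integral is a linear expression in $g_0$. We obtain a system $\partial_{y_1}g=A(\mathbf y)g$, with $A$ holomorphic on $\prod\Delta_j$. By (3.4) with $l=1$, the matrix $A$ has order $1$ and norm at most some $C$.

Along a segment of length $\ell$, the Picard series with initial value bounded by $\varpi_{\deg}$ is majorized in degree $d$ by

$$\sum_{j\ge0}\frac{(C\ell)^j}{j!}\,\varpi_{d+j}=\varpi_d\,(1-\varepsilon C\ell)^{-d-1-L/\varepsilon}. \tag{4.1}$$

Since $\varepsilon$ is arbitrarily small, the series converges on all of $\Delta_1$ and has a uniformly tempered sum. It agrees with the given germ, because the remainder after $j$ iterations is bounded by the $j$-th term of (4.1).

Each correlator is a rational function with known denominator and a numerator of bounded degree. It is determined by finitely many values, so (3.1) continues it along with the data. Conditions (a)–(d) persist by the identity theorem. The continuation is tempered by Theorem 3.2. ∎

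### 4.2 Composition with degenerate vertex operators

**Theorem 4.2.** *Let $\boldsymbol\theta$ be generic and $m\ge1$. For $F\in\mathcal B_{m-1}(\boldsymbol\theta+\beta\mathbf h_i)$, the series $F(\Psi_i(y_m)|\boldsymbol\theta\rangle)$ converges as long as $y_m\neq0$ is closer to $0$ than all other insertions. Its sum is a tempered block, denoted $F\otimes i$. This gives an isomorphism*

$$\bigoplus_{i=1}^N\mathcal B_{m-1}(\boldsymbol\theta+\beta\mathbf h_i)\ \xrightarrow{\ \sim\ }\ \mathcal B_m(\boldsymbol\theta), \tag{4.2}$$

*which commutes with continuation in $y_1,\dots,y_{m-1}$.*

*Proof.* Write $y=y_m$ and $u_s=u_s(\boldsymbol\theta)$. Let $\mathcal C$ be a small circle about $0$ enclosing $y$, with all other insertions and the discs $\Omega_i$ outside. Put $g_k=y^k\langle\psi_k(y)X\rangle$.

*The differential system.* For $z$ inside $\mathcal C$, conditions (b) and (c) give

$$z^{s-1}\langle U_s(z)X\rangle=\frac{u_sg_0}{z}+\frac{\beta g_{s-1}}{z-y}+Y_s(z),\qquad Y_s(z)=\oint_{\mathcal C}\frac{\zeta^{s-1}\langle U_s(\zeta)X\rangle}{\zeta-z}\frac{d\zeta}{2\pi i}. \tag{4.3}$$

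Comparing constant terms at $z=y$ turns (d) into

$$\beta^{-1}y\partial_yg_{s-1}=(s-1)\alpha\,g_{s-1}-g_s+u_sg_0+yY_s(y). \tag{4.4}$$

For $X=X_\nu$ this reads $y\partial_yg=(R+yA(y))g$, where $R$ is a constant $N\times N$ matrix. By Proposition 3.1, $A(y)=\sum A_jy^j$ is holomorphic at $y=0$, and $A_j$ has order $1$ and norm at most $C^{j+1}$.

The matrix $R$ has order $1$, since $R_{kl}=0$ for $l>k+1$. Eliminating $g_1,\dots,g_{N-1}$ and using (2.3) shows that its eigenvalues are the $\lambda_i=\lambda_i(\boldsymbol\theta)$. The corresponding eigenvectors $\kappa^{(i)}$ can be normalized by $\kappa^{(i)}_0=1$.

*Frobenius series.* We seek a fundamental solution $H(y)y^R$ with $H=\sum H_\ell y^\ell$ and $H_0=1$. The coefficients of $H$ and of $\tilde H=H^{-1}$ satisfy

$$(\ell-\operatorname{ad}R)H_\ell=\sum_jA_jH_{\ell-1-j},\qquad(\ell-\operatorname{ad}R)\tilde H_\ell=-\sum_j\tilde H_{\ell-1-j}A_j .$$

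The operator $\ell-\operatorname{ad}R$ is invertible for $\ell\ge1$, and

$$(\ell-\operatorname{ad}R)^{-1}=\sum_{p<2N-2}\frac{(\operatorname{ad}R)^p}{\ell^{p+1}}+O(\ell^{1-2N}).$$

The $p$-th term raises the order by at most $p$. The remainder, like any linear map on $N\times N$ matrices, raises it by at most $2N-2$.

Thus $H_\ell$ and $\tilde H_\ell$ are sums of at most $C^\ell$ terms. Each term has order $S=\sum_tp_t$ and norm at most $C^\ell\prod_t\ell_t^{-p_t}$, where $1\le p_t<2N$ and $1\le\ell_1<\ell_2<\dots\le\ell$. As $\ell_t\ge t$, the product is at most $(2N)^S/S!$. Moreover $S\le2N\ell$, and for $\varepsilon\le\frac12$,

$$\varpi_{d+S}/S!\le2^{d+1+L/\varepsilon}\,\varpi_d .$$

Consequently $H$ and $\tilde H$ converge on a disc independent of $\varepsilon$ and preserve tempered vectors. The tempered solutions are therefore exactly the vectors $H(y)y^Ra$ with $a$ tempered.

*Convergence.* The series $F(\Psi_i(y)|\boldsymbol\theta\rangle)$ is $y^{\lambda_i}$ times a formal power series. By (2.4), the vector $(z-y)z^sU_s(z)\Psi_i(y)|\boldsymbol\theta\rangle$ is regular at $z=0$ to each order in $y$, with value $-yu_s\Psi_i(y)|\boldsymbol\theta\rangle$. Hence (3.2) and (4.4) hold as identities of formal series. So does (3.1), because the equations at $y=0$ form a contraction.

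It follows that $g$ is the Frobenius solution with leading coefficient $\kappa^{(i)}\otimes f$, where $f$ is the data of $F$. It converges and is tempered. By (3.1) all correlators converge, and they satisfy (a)–(d). The full domain of convergence follows from Theorem 4.1.

*Bijectivity.* Injectivity follows by taking leading terms. Now let $G\in\mathcal B_m(\boldsymbol\theta)$. The description of tempered solutions, together with (3.1), gives

$$G=\sum_iG_i,\qquad G_i=y^{\lambda_i}\bigl(F_i+O(y)\bigr),$$

with $y^{-\lambda_i}G_i$ holomorphic at $0$. Each $G_i$ is a tempered block, being an eigencomponent of the monodromy around $0$.

The system $F_i$ is tempered and inherits all conditions away from $0$. Letting $y\to0$ in (4.3), we find a pole of order at most $s$ at $0$, with leading coefficient $u_s+\beta\kappa^{(i)}_{s-1}$. The same computation for $\langle\boldsymbol\theta+\beta\mathbf h_i|U_s(z)\Psi_i(y)|\boldsymbol\theta\rangle$ identifies this number with $u_s(\boldsymbol\theta+\beta\mathbf h_i)$. Thus $F_i\in\mathcal B_{m-1}(\boldsymbol\theta+\beta\mathbf h_i)$, and $G_i=F_i\otimes i$ because their leading coefficients agree.

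Compatibility with continuation follows from the identity theorem. ∎

For $m=1$, continuation along a loop $\gamma$ is therefore an $N\times N$ matrix whose entries are operators between the spaces $\mathcal B_0(\boldsymbol\theta+\beta\mathbf h_i)$.

**Remark 4.3.** The decomposition $G=\sum G_i$ holds at any puncture where the exponents $\lambda_i(\boldsymbol\theta_a)$ are distinct modulo $\mathbb Z$. At infinity, replace the factor $\zeta-y$ in $\Pi$ by $1-\zeta/y$, and multiply by $z^s$ instead of $z^{s-1}$ in (4.3). The terms then have the form $y^{\lambda_i(\boldsymbol\theta_{n-1})-\beta^2}$ times a function holomorphic at infinity.

**Remark 4.4.** The growth exponent cannot be increased. Let $N=n=3$, $x_1=1$, and write $\Psi_i(y)|\boldsymbol\theta\rangle=\sum y^{\lambda_i+k}v_k$. By (4.4), the part of $v_k$ of spin $3k$ is $c_kU_{3,-1}^k|\boldsymbol\theta+\beta\mathbf h_i\rangle$, with $|c_k|\ge C^{-k}k!^{-3}$. Modulo lower spin, the Ward identities replace $U_{3,-1}$ by $w^2(w-1)^2U_3(w)$. Hence $F(v_k)=c'_kf(k)$ plus a combination of $f(0),\dots,f(k-1)$, where $|c_k'|\ge C^{-k}k!^{-3}$. For any prescribed moduli with $\limsup|f(k)|^{1/k}/k^3=\infty$, the phases can be chosen successively so that the series has radius of convergence zero.

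### 4.3 Braiding

Take the base point $0<y_m\ll\dots\ll y_1\ll1$. By Theorem 4.1, the braid group $\mathrm{Br}_m$ of $\Sigma$ acts on $\mathcal B_m(\boldsymbol\theta)$. We denote the action by $\rho$, and the counterclockwise exchange of $y_k$ and $y_{k+1}$ by $\sigma_k$. Put $\varkappa=q-q^{-1}$.

**Proposition 4.5.** *Let $F\in\mathcal B_{m-2}(\boldsymbol\eta)$ with $\boldsymbol\eta$ generic, let $t_i=e^{2\pi i\beta\eta_i}$, and write $\sigma=\rho(\sigma_{m-1})$. Then $\sigma-\sigma^{-1}=\varkappa$ and $\sigma(F\otimes i\otimes i)=q\,F\otimes i\otimes i$. For $i\ne j$,*

$$\sigma(F\otimes j\otimes i)=a_{ji}\,F\otimes j\otimes i+b_{ji}\,F\otimes i\otimes j,$$

*with numerical coefficients satisfying*

$$a_{ji}=\frac{\varkappa\,t_j}{t_j-t_i},\qquad b_{ji}b_{ij}=1+a_{ji}a_{ij}. \tag{4.5}$$

*Proof.* Relabel the last two points as $y_1,y_2$, and put $\boldsymbol\theta=\boldsymbol\eta-\beta\mathbf h_i-\beta\mathbf h_j$. Up to a product of powers, $F\otimes j\otimes i$ is a power series in $y_1$ and $y_2/y_1$. Under the scaling $(y_1,y_2)\mapsto(\xi y_1,\xi y_2)$ it is therefore $\xi^\Delta$ times a function holomorphic at $\xi=0$. The leading coefficient is $\mathcal G_{ji}F$, where

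$$\mathcal G_{ji}=\langle\boldsymbol\eta|\Psi_j(y_1)\Psi_i(y_2)|\boldsymbol\theta\rangle .$$

Laurent coefficients in $\xi$ commute with continuation in $y_2/y_1$. By genericity, $\Delta$ modulo $\mathbb Z$ determines the pair $\{i,j\}$. Thus $\sigma$ acts by the same numerical matrix as on the functions $\mathcal G_{ji}$ and $\mathcal G_{ij}$, which are linearly independent for $i\ne j$. The case $i=j$ follows from $\mathcal G_{ii}=(y_1y_2)^{\lambda_i}(y_1-y_2)^{\beta^2}$.

Let $f_k^{(a)}$ be $\mathcal G_{ji}$ with $\psi_k$ in place of $\psi$ at $y_a$. On the sphere with two punctures,

$$z^{s-1}\langle U_s(z)\rangle=\frac{u_s\mathcal G_{ji}}z+\beta\sum_{a=1,2}\frac{y_a^{s-1}f^{(a)}_{s-1}}{z-y_a}.$$

By (2.4), $\partial_1f_k^{(1)}=\beta^2f_k^{(2)}/(y_1-y_2)$ plus terms with regular coefficients, and symmetrically for $\partial_2f_k^{(2)}$. Homogeneity gives the remaining derivatives.

On the line $y_{1,2}=1\pm x$ we obtain a Fuchsian system of size $2N$. Its residue at $x=0$ is $\beta^2P$, where $P$ interchanges $f^{(1)}$ and $f^{(2)}$, and it is invariant under $x\mapsto-x$ combined with $P$. If $2\beta^2\notin\mathbb Z$, the exchange is conjugate to $Pe^{i\pi\beta^2P}$, whose eigenvalues are $q$ and $-q^{-1}$. This proves $\sigma-\sigma^{-1}=\varkappa$. The relation extends to all $\beta$ by continuity of the monodromy of the system.

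Finally, let $Z$ be the loop of $y_2$ around $0$. Then $Z'=\sigma Z\sigma$ is the loop of $y_1$ around $0$ and $y_2$. For $i\ne j$, their eigenvalues on $F\otimes j\otimes i$ are in the ratio $t_i:t_j$. The diagonal entries of $\sigma Z=Z'(\sigma-\varkappa)$ and $\sigma^2=\varkappa\sigma+1$ now give (4.5). ∎

## 5 Verlinde loop operators and isomonodromic tau functions

### 5.1 Action of the skein algebra

The HOMFLYPT skein algebra $\mathcal S_q(\Sigma)$ is spanned by isotopy classes of oriented links in $\Sigma\times[0,1]$, with the product given by stacking. The relations are

$$q^NL_+-q^{-N}L_-=\varkappa L_0,\qquad\bigcirc=[N]=q^{N-1}+q^{N-3}+\dots+q^{1-N}. \tag{5.1}$$

Fix a generic class of weights at $0$ modulo $\beta\mathbb Z^N$. An *operator of level $m$* is a family $T$ of endomorphisms $T^{\boldsymbol\theta}$ of the spaces $\mathcal B_m(\boldsymbol\theta)$ in this class. By (4.2), it induces an operator $T\otimes1$ of level $m+1$. For $m\ge1$, define its partial trace on $\mathcal B_{m-1}(\boldsymbol\eta)$ by

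$$E(T)=\sum_{i=1}^N\omega_i(\boldsymbol\eta)\bigl(T^{\boldsymbol\eta-\beta\mathbf h_i}\bigr)_{ii},\qquad\omega_i(\boldsymbol\eta)=\prod_{k\ne i}\frac{\sin\pi\beta(\eta_i-\eta_k-\beta)}{\sin\pi\beta(\eta_i-\eta_k)} .$$

The indices $ii$ refer to the decomposition (4.2). Clearly $E((T'\otimes1)T(T''\otimes1))=T'E(T)T''$.

**Lemma 5.1.** *Let $\sigma=\rho(\sigma_{m-1})$, and let $T$ have level $m-1\ge1$. Then*

$$E(1)=[N],\qquad E(\sigma^{\pm1})=q^{\pm N},\qquad E\bigl(\sigma(T\otimes1)\sigma^{-1}\bigr)=E(T)\otimes1 .$$

The proof is in Appendix C.

We use the Alexander and Markov theorems for the handlebody $\Sigma\times[0,1]$, due to Häring-Oldenburg and Lambropoulou [HL, Theorems 2 and 5, Lemma 1]. Every link is the closure of a braid $b\in\mathrm{Br}_m$, with closing arcs near a distinguished boundary component, here the puncture $0$. Two closures are isotopic exactly when the braids are related by the moves

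$$b\sim\sigma_k^{-1}b\,\sigma_k,\qquad b_1b_2\sim b_1\sigma_m^{\pm1}b_2\qquad(b,b_1,b_2\in\mathrm{Br}_m).$$

Let $e(b)$ be the total exponent of the generators $\sigma_k$ in $b$. We define the *Verlinde loop operator* of the closure $L$ of $b$ by

$$V_L=q^{-Ne(b)}E^m(\rho(b)).$$

For a one-strand braid, this is the weighted trace of the monodromy matrix along the loop.

**Theorem 5.2.** *For all $N\ge2$, $\beta\ne0$ and generic $\boldsymbol\theta$, the map $L\mapsto V_L$ is a well-defined algebra homomorphism $\mathcal S_q(\Sigma)\to\operatorname{End}\mathcal B_0(\boldsymbol\theta)$.*

*Proof.* We have $\omega_i(\boldsymbol\eta)=\mathsf d(\boldsymbol\eta-\beta\mathbf h_i)/\mathsf d(\boldsymbol\eta)$, where $\mathsf d(\boldsymbol\eta)=\prod_{k<l}\sin\pi\beta(\eta_k-\eta_l)$. So $E^m$ is a sum of diagonal entries indexed by $(i_1,\dots,i_m)$, with weights that do not depend on the order of the indices. By Proposition 4.5, $\rho(\sigma_k)$ acts by numerical matrices that only reorder indices. This gives invariance under the first move. Invariance under the second follows from $E(\sigma^{\pm1})=q^{\pm N}$.

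The braiding procedure of [HL] leaves a crossing of two downward arcs untouched. The three links in (5.1) are therefore closures of $b_1\sigma_kb_2$, $b_1\sigma_k^{-1}b_2$ and $b_1b_2$. The first relation follows from $\sigma-\sigma^{-1}=\varkappa$, and the second from $E(1)=[N]$.

For an operator $T$ of level $k$, put

$$S(T)=\rho(\sigma_1\cdots\sigma_k)\,(T\otimes1)\,\rho(\sigma_1\cdots\sigma_k)^{-1}.$$

On braids, $S$ adds a new first strand, with all the old strands passing on one side of it. If $b\in\mathrm{Br}_m$ and $b'\in\mathrm{Br}_{m'}$, the product of their closures is the closure of $b\,S^m(b')$.

Lemma 5.1 gives $E\circ S=S\circ E$ on levels $k\ge1$. For $T$ of level zero, $S^m(T)=T\otimes1\otimes\dots\otimes1$, because the $\rho(\sigma_k)$ are numerical. Hence

$$E^{m+m'}\bigl(\rho(b)\,S^m(\rho(b'))\bigr)=E^m(\rho(b))\,E^{m'}(\rho(b')).$$

The exponents $e$ add, which proves multiplicativity. ∎

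### 5.2 The case $c=N-1$

Now let $\beta=1$, so that $\alpha=0$ and $q=-1$. Consider a Fuchsian system

$$\Phi'=\Phi A,\qquad A(z)=\sum_{a<n-1}\frac{A_a}{z-x_a},$$

where $A_a$ has eigenvalues $\boldsymbol\theta_a$ and $\sum A_a$ has eigenvalues $\boldsymbol\theta_{n-1}$. Denote its monodromy matrices by $M_\gamma$. Define a family of correlators $F_A$ by the determinant of size $kN$

$$\sum_{s_1,\dots,s_k=0}^N\Bigl\langle\prod_jU_{s_j}(z_j)\Bigr\rangle\prod_j\xi_j^{N-s_j}=\det\Bigl[\bigl(\xi_j+A(z_j)\bigr)\delta_{jl}+\frac{1-\delta_{jl}}{z_j-z_l}\Bigr]_{j,l=1}^k . \tag{5.2}$$

This is the free-fermion block of [G, GM], divided by its value on the highest weight vectors, which is the tau function. The energy-momentum tensor has expectation $\frac12\operatorname{Tr}A(z)^2$, whose residues are the isomonodromic Hamiltonians.

**Theorem 5.3.** *Let $\boldsymbol\theta$ be generic. Then $F_A$ is a tempered block, and*

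$$V_LF_A=\prod_{\gamma\subset L}\bigl((-1)^{N-1}\operatorname{Tr}M_\gamma\bigr)\cdot F_A , \tag{5.3}$$

*where the product runs over the components of $L$. Suppose also that the monodromy is irreducible and that the components of each $\boldsymbol\theta_a$ are distinct modulo $\mathbb Z$. Then every tempered block satisfying (5.3) is proportional to $F_A$.*

*Proof.* Introduce free fermions $\chi^i={:}e^{\phi_i}{:}$ and $\bar\chi_i={:}e^{-\phi_i}{:}$, with the usual sign factors. Then $\sum_sU_st^s={:}\exp(t\sum_i\chi^i\bar\chi_i){:}$ in the fermionic normal ordering, so the currents are $GL_N$-invariant. We may take $\Psi_i=\chi^i$, since rescaling $\Psi_i$ does not affect $E$.

*Existence.* Normalize $\Phi$ to be $z^{\operatorname{diag}\boldsymbol\theta}$ times an invertible holomorphic matrix near $0$. Apply Wick's theorem with the kernel

$$\langle\chi(z)\bar\chi(w)\rangle=\frac{\Phi(z)\Phi(w)^{-1}}{z-w}.$$

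This defines a functional $\mathcal F$ on the fermionic Fock space $\bigoplus_{\boldsymbol\eta\in\boldsymbol\theta+\mathbb Z^N}\mathsf M_{\boldsymbol\eta}$ at $0$, with arbitrary insertions of currents. Conjugating the Wick determinant by the matrices $\Phi(z_j)$ gives (5.2).

Condition (a) holds because the kernel has the standard singularity, and (b) follows by expanding the determinant. A correlator of spin $D$ is a sum of at most $C^D$ minors of size $D$. At separation $\delta D^{-1/2}$, each row has squared norm $O(D\log(D+1))$. Hadamard's inequality bounds the correlator by $(CD\log(D+1))^{D/2}$, so it is tempered.

The same arguments apply with finitely many extra fermions. Thus the restrictions $F_{\boldsymbol\eta}$ of $\mathcal F$ to the neutral summands are tempered blocks, and

$$F_{\boldsymbol\eta}\otimes i_1\otimes\dots\otimes i_m=\mathcal F\bigl(\chi^{i_1}(y_1)\cdots\chi^{i_m}(y_m)\,|\boldsymbol\eta-\textstyle\sum_j\mathbf h_{i_j}\rangle\bigr).$$

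A braid acts on these functions by monodromy matrices on the indices and by a signed permutation. Taking the trace gives $(-1)^{e(b)}\prod\operatorname{Tr}M_\gamma$. Since $\omega_i=(-1)^{N-1}$, the total sign is $(-1)^{(N-1)(m+e(b))}$. The parity of $m+e(b)$ is that of the number of components, which proves (5.3).

*Uniqueness.* Write $\rho(\gamma)(F\otimes j)=\sum_i(\mathsf m(\gamma)_{ij}F)\otimes i$. At $\beta=1$, the generator $\sigma_1$ acts as minus the transposition of indices. Modulo $\sigma_1^2$, loops of different strands commute in $\mathrm{Br}_2$. Therefore all the operators $\mathsf m(\gamma)_{ij}$ commute.

The blocks just constructed satisfy

$$\mathsf m(\gamma)_{ij}F_{\boldsymbol\eta}=\mathsf R(\gamma)_{ij}\,F_{\boldsymbol\eta+\mathbf h_i-\mathbf h_j},\qquad \mathsf R(\gamma)=M_\gamma^{T}. \tag{5.4}$$

Let $F'$ be another solution of (5.3), and restrict the operators to the module it generates. There $\operatorname{Tr}\mathsf m(\gamma)=\operatorname{Tr}\mathsf R(\gamma)$.

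By Burnside's theorem there are $e_{ij}\in\mathbb C[\pi_1(\Sigma)]$ such that the $\mathsf R(e_{ij})$ are the matrix units. The loop around $0$ acts by the same diagonal matrix with simple spectrum in $\mathsf m$ and in $\mathsf R$. After multiplying $e_{ij}$ on both sides by its spectral projectors, $\mathsf m(e_{ij})$ has a single entry $r_{ij}$, in position $(i,j)$.

Comparing traces of products gives $r_{ii}=1$, $r_{ij}r_{jk}=r_{ik}$ and $\mathsf m(\gamma)_{ij}=\mathsf R(\gamma)_{ij}r_{ij}$. Applying the $r_{ij}$ to $F'$, we obtain blocks $F'_{\boldsymbol\eta}$ satisfying (5.4). Together they define a functional $\mathcal F'$ on the neutral part of the fermionic Fock space.

For a state $v$ of charge $-1$, the column $\mathcal F'(\chi(y)v)$ has the same monodromy as $\Phi(y)$. By Remark 4.3, the function $\Phi(y)^{-1}\mathcal F'(\chi(y)v)$ is holomorphic on $\mathbb C^\times$ and vanishes at infinity. Expanding $\Phi(y)^{-1}\chi(y)=\sum\hat\chi_ky^k$ at $0$, we conclude that $\mathcal F'(\hat\chi_kv)=0$ for $k\ge0$.

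Up to an invertible matrix, these $\hat\chi_k$ are the creation modes of $\chi$ plus modes that raise the energy less. Every excited neutral basis state contains a creation mode of $\chi$. By induction on the energy, $\mathcal F'$ is determined by $\mathcal F'(|\boldsymbol\theta\rangle)$. The same applies to $\mathcal F$, so the two functionals are proportional. A block is determined by its expansions at $0$, hence $F'$ is proportional to $F_A$. ∎

**Corollary 5.4.** *Fix the weights, with $\boldsymbol\theta$ generic at $\beta=1$. Let $L_1,\dots,L_p$ be links whose eigenvalues (5.3) are linearly independent functions of $A$. Then $V_{L_1},\dots,V_{L_p}$ are linearly independent for all $\beta$ outside a countable set. Here the components of $\boldsymbol\theta_{n-1}$ are shifted by a common amount to preserve charge conservation.*

*Proof.* Choose $p$ systems for which the matrix of eigenvalues is invertible. Let $F_j^\beta$ be the block at parameter $\beta$ with the same data as the $j$-th system. It exists and is tempered by Theorem 3.2.

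The value of $V_{L_i}F_j^\beta$ on the highest weight vectors is computed from these data by finitely many applications of (3.1), Picard series, and the matrices $H^{\pm1}$. Only finitely many shifts of $\boldsymbol\theta$ occur. All these operations are holomorphic in $\beta$, with locally uniform estimates, outside a discrete set of resonances not containing $1$.

The determinant of the $p\times p$ matrix of values is thus holomorphic on a connected domain and non-zero at $\beta=1$. Its zeros, and the values of $\beta$ at which $\boldsymbol\theta$ is not generic, form a countable set. ∎

## 6 Discussion

The punctures have been kept fixed throughout. We have not proved convergence for the composition of two general vertex operators, and this may require a class smaller than the tempered one. Finding that class is a natural next step towards a bootstrap for Toda theory with general fields.

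Tempered blocks are defined in terms of $\alpha$ alone. The substitution $\beta\mapsto-1/\beta$ therefore gives a second skein algebra action on the same space. We expect the two actions to commute and to be independent of the puncture used to define the trace. Their spectral theory should give bases of vertex operators at generic $c$, replacing the eigenvectors of Theorem 5.3.

Finally, Proposition 3.1 uses only Lemma 2.1 and a Cauchy kernel with prescribed poles. This suggests that the construction extends to surfaces of higher genus.

## Appendix A. Bilocal operator products

We prove Lemma 2.1. Apply all fields to the vacuum, so that they take values in a commutative algebra. Put

$$x=z-w,\qquad p=\tfrac\alpha2(\partial_z-\partial_w),\qquad P=\alpha(\partial_z+\partial_w),\qquad h=p^2-x^{-2}.$$

For one boson, Wick's theorem gives

$$(\alpha\partial_z+J(z))(\alpha\partial_w+J(w))=\tfrac14P^2-h+f_1P+f_2\,xp+f_3,$$

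where the $f_i$ are regular and even in $x$.

The operators $f\,(xp)^\epsilon h^kP^l$, with $f$ regular and even and $\epsilon\in\{0,1\}$, span an algebra. This follows from

$$[h,f]=2\alpha\,\frac{\partial_xf}{x}\,xp+\alpha^2\partial_x^2f,\qquad[h,xp]=2\alpha h,\qquad(xp)^2=x^2h+1+\alpha\,xp .$$

Different bosons commute, so $L(z)L(w)$ belongs to this algebra. Hence $L(z)L(w)=\sum g_{jl}\,m_jP^l$ with regular $g_{jl}$, where $m_{2k}=h^k$ and $m_{2k+1}=ph^k$.

Each $m_j$ has the form $p^j+\sum_{r\ge2}\gamma_{jr}x^{-r}p^{j-r}$, with $\gamma_{jr}$ polynomial in $\alpha$. Let $\Gamma_{jl}$ be the coefficient of $p^jP^l$ in $L(z)L(w)$. Inverting a unitriangular relation gives

$$g_{jl}=\Gamma_{jl}+\sum_{r\ge2}\gamma'_{jr}\,x^{-r}\,\Gamma_{j+r,l}.$$

The $\Gamma_{jl}$ with $j+l=2N-d$ have the same linear span as the products $U_u(z)U_v(w)$ with $u+v=d$. Taking linear combinations yields (2.2). ∎

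## Appendix B. Existence of blocks with prescribed data

Let $m=0$ and $\mathcal M=\bigotimes_a\mathsf M_{\boldsymbol\theta_a}$, with the right Verma module at infinity. Filter $\mathcal M$ by the total spin of PBW monomials. For a rational function $\varphi$ regular on $\Sigma$, put

$$U_s[\varphi]=\sum_a\operatorname*{Res}_{z=x_a}\varphi(z)U_s(z)\,dz ,$$

where the $a$-th term acts on the $a$-th factor. Let $I$ be the sum of the images of these operators, and $\mathcal H=\mathcal M/I$. A functional on $\mathcal H$ is a conformal block in the usual sense. It defines a system of correlators by the strong residue theorem [FB, Chapter 10].

By (2.2), $\operatorname{gr}\mathcal M$ is the polynomial ring in the creation modes. The operator $U_s[\varphi]$ acts on it as multiplication by a linear form. This form records the Laurent coefficients of $\varphi$ of order less than $s-1$ at the finite punctures, and of order greater than $s-1$ at infinity.

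By partial fractions, the map from $\varphi$ to this form has a cokernel of dimension $d_s$. It is injective, except that constants map to zero for $s=1$. The operator $U_1[1]$ itself vanishes by charge conservation. Discarding it, we obtain operators $\mathsf U_i$ that generate $I$ and have linearly independent symbols $\ell_i$.

We claim that $\operatorname{gr}I=(\ell_i)$. Multiply the regular combination in (2.2) by $\varphi(z)\varphi'(w)$, and sum its double residues over all punctures in the two possible orders. The results are equal. Expand the powers of $z-w$ in the variable of the field that acts first. This writes $[U_s[\varphi],U_t[\varphi']]$ as a sum, finite on each vector, of terms $U_u[\varphi'']Z$. Here $Z$ is a mode of spin $v$ and $u+v\le s+t-2$. Terms with $u=0$ vanish by the residue theorem.

Now suppose that the leading terms of $\sum\mathsf U_iv_i$ cancel. All relations among independent linear forms are Koszul relations. Thus, modulo lower terms, $v_i=\sum_j\mathsf U_jv_{ij}$ with $v_{ij}=-v_{ji}$. The commutator formula rewrites $\sum\mathsf U_iv_i$ as a similar sum with terms of smaller spin. Induction proves the claim.

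So $\operatorname{gr}\mathcal H$ is a polynomial ring with $d_s$ generators of degree $s$. The dimension of $\mathcal H_{\le D}$ is therefore the number of $\nu$ with $|\nu|\le D$. Each such datum $f(\nu)$ is the value of the functional on an element of $\mathcal H_{\le D}$, and these elements span $\mathcal H_{\le D}$ by Proposition 3.1. Hence they form a basis.

Every vector $f$ thus comes from a functional on $\mathcal H$. Since the data determine the correlators, so does every system of correlators with $m=0$. ∎

## Appendix C. Identities for the partial trace

We prove Lemma 5.1. The computations are identities of rational functions, so we may assume $\varkappa\ne0$. Work on $\mathcal B_{m-1}(\boldsymbol\xi)$, with $\tau_k=e^{2\pi i\beta\xi_k}$ and $\omega_i=\omega_i(\boldsymbol\xi)$. Partial fractions give

$$\varphi(u):=\prod_k\frac{q^{-1}u-q\tau_k}{u-\tau_k}=q^{-N}-\sum_i\frac{\varkappa\,\tau_i\omega_i}{u-\tau_i}.$$

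Setting $u=0$ yields $\sum\omega_i=[N]$.

Put $\upsilon_j=q^2\tau_j$. By Proposition 4.5, the diagonal coefficients of $\sigma$ and $\sigma^{-1}$ on $F\otimes j\otimes i$ are

$$a_j(i)=\frac{\varkappa\,\upsilon_j}{\upsilon_j-\tau_i},\qquad\bar a_j(i)=\frac{\varkappa\,\tau_i}{\upsilon_j-\tau_i},$$

also for $i=j$. The equality $\varphi(\upsilon_j)=0$ gives $E(\sigma^{-1})=q^{-N}$. Then $E(\sigma)=q^{-N}+\varkappa[N]=q^N$.

Let $\boldsymbol\eta=\boldsymbol\xi+\beta\mathbf h_j$. The $(j',j)$ entry of $E(\sigma(T\otimes1)\sigma^{-1})$ is

$$T^{\boldsymbol\xi}_{j'j}\sum_i\omega_i\,a_{j'}(i)\,\bar a_j(i)+\delta_{jj'}\sum_{i\ne j}\omega_i\,b_{ji}b_{ij}\,T^{\boldsymbol\eta-\beta\mathbf h_i}_{ii}.$$

For $j\ne j'$, the first sum is proportional to $\varphi(\upsilon_j)-\varphi(\upsilon_{j'})=0$. For $j=j'$, it equals

$$\varkappa\,\upsilon_j\varphi'(\upsilon_j)=\prod_{k\ne j}\frac{q(\tau_j-\tau_k)}{q^2\tau_j-\tau_k}=\omega_j(\boldsymbol\eta).$$

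With $t_k=e^{2\pi i\beta\eta_k}$, formula (4.5) gives, for $i\ne j$,

$$b_{ji}b_{ij}=\frac{(qt_i-q^{-1}t_j)(q^{-1}t_i-qt_j)}{(t_i-t_j)^2}=\frac{\omega_i(\boldsymbol\eta)}{\omega_i(\boldsymbol\xi)} .$$

The entry is therefore $\delta_{jj'}\sum_i\omega_i(\boldsymbol\eta)\,T_{ii}^{\boldsymbol\eta-\beta\mathbf h_i}$, which is the corresponding entry of $E(T)\otimes1$. ∎

## References

[A] T. Arakawa, *Representation theory of W-algebras*, Invent. Math. 169 (2007), 219–320.

[AGGTV] L. F. Alday, D. Gaiotto, S. Gukov, Y. Tachikawa, H. Verlinde, *Loop and surface operators in N=2 gauge theory and Liouville modular geometry*, arXiv:0909.0945.

[BGKRX] G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, *Virasoro conformal blocks and modular functor from Liouville CFT*, arXiv:2610.03540.

[BS] P. Bouwknegt, K. Schoutens, *W symmetry in conformal field theory*, Phys. Rep. 223 (1993), 183–276.

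[BW] P. Bowcock, G. M. T. Watts, *Null vectors, 3-point and 4-point functions in conformal field theory*, Theor. Math. Phys. 98 (1994), 350–356.

[CGT] I. Coman, M. Gabella, J. Teschner, *Line operators in theories of class S, quantized moduli space of flat connections, and Toda field theory*, arXiv:1505.05898.

[CPT] I. Coman, E. Pomoni, J. Teschner, *Toda conformal blocks, quantum groups, and flat connections*, arXiv:1712.10225.

[DGOT] N. Drukker, J. Gomis, T. Okuda, J. Teschner, *Gauge theory loop operators and Liouville theory*, arXiv:0909.1105.

[FB] E. Frenkel, D. Ben-Zvi, *Vertex algebras and algebraic curves*, 2nd ed., AMS, 2004.

[FL] V. A. Fateev, S. L. Lukyanov, *The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry*, Int. J. Mod. Phys. A 3 (1988), 507–520.

[G] P. Gavrylenko, *Isomonodromic τ-functions and $W_N$ conformal blocks*, arXiv:1505.00259.

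[GIL12] O. Gamayun, N. Iorgov, O. Lisovyy, *Conformal field theory of Painlevé VI*, arXiv:1207.0787.

[GIL18] P. Gavrylenko, N. Iorgov, O. Lisovyy, *Higher rank isomonodromic deformations and W-algebras*, arXiv:1801.09608.

[GM] P. Gavrylenko, A. Marshakov, *Free fermions, W-algebras and isomonodromic deformations*, arXiv:1605.04554.

[GR] D. Gaiotto, M. Rapčák, *Miura operators, degenerate fields and the M2-M5 intersection*, arXiv:2012.04118.

[GT] D. Gaiotto, J. Teschner, *Quantum analytic Langlands correspondence*, arXiv:2402.00494.

[H] Q. Hao, *Nonabelianization map for the $W_{3,c=2}$ conformal blocks. Part I*, arXiv:2611.31232.

[HL] R. Häring-Oldenburg, S. Lambropoulou, *Knot theory in handlebodies*, J. Knot Theory Ramifications 11 (2002), arXiv:math/0405502.

[HN] Q. Hao, A. Neitzke, *A new construction of c=1 Virasoro blocks*, arXiv:2407.04483.

[ILT] N. Iorgov, O. Lisovyy, J. Teschner, *Isomonodromic tau-functions from Liouville conformal blocks*, arXiv:1401.6104.

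[L] S. L. Lukyanov, *Quantization of the Gel'fand–Dikii brackets*, Funct. Anal. Appl. 22 (1988), 255–262.

[LF] B. Le Floch, *Convergence of Nekrasov instanton sum with adjoint matter*, arXiv:2602.19425.

[O] L. V. Ovsyannikov, *A singular operator in a scale of Banach spaces*, Soviet Math. Dokl. 6 (1965), 1025–1028.

[P] T. Procházka, *Exploring $W_\infty$ in the quadratic basis*, arXiv:1411.7697.

[W] H. Wenzl, *Hecke algebras of type $A_n$ and subfactors*, Invent. Math. 92 (1988), 349–383.
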